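\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Case}[2]{\noindent {\bf Case #1:} \emph{#2}}

\title{On the cycle lengths of Hamiltonian graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jacobson and Lehel conjectured in 1999 that an $n$-vertex regular Hamiltonian graph of degree at least $3$ has cycles of $\Omega(n)$ different lengths, and Verstra\"ete asked whether minimum degree $3$ is already enough. We prove both statements, improving the bound $n^{1-o(1)}$ of Buci\'c, Gishboliner and Sudakov. More generally, if $m$ vertices of a path are incident with chords, then the ends of the path are joined by paths of $\Omega(m)$ different lengths. In regular graphs, linearly many cycle lengths occur above $(1-\varepsilon)n$ for every fixed $\varepsilon>0$.
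\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The study of cycle lengths in Hamiltonian graphs goes back to Bondy \cite{Bondy}. He proved that an $n$-vertex Hamiltonian graph with at least $n^2/4$ edges has cycles of all lengths from $3$ to $n$, unless it is $K_{n/2,n/2}$. A sparse graph may miss many lengths, and the question becomes how many must occur. For a graph $G$, let $s(G)$ be the number of different lengths of its cycles.

In 1999 Jacobson and Lehel conjectured that $s(G)=\Omega(n)$ for every $k$-regular Hamiltonian graph on $n$ vertices with $k\geq 3$, see \cite{BGS, MPRRW}. Verstra\"ete \cite{V} proposed the stronger statement in which regularity is replaced by the condition $\delta(G)\geq 3$.

Milans, Pfender, Rautenbach, Regen and West \cite{MPRRW} showed that a Hamiltonian graph with $n+p$ edges satisfies $s(G)>\sqrt p-\frac12\ln p-1$, which gives $\Omega(\sqrt n)$ in both problems. Buci\'c, Gishboliner and Sudakov \cite{BGS} raised this to $n^{1-o(1)}$, the best general bound that we know of. A linear bound was obtained by Friedman and Krivelevich \cite{FK} for expanders.

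Our first result settles both problems. Throughout the paper we put $\rho:=10^{-17}$.

\begin{theorem}\label{thm:cycles}
Let $G$ be a Hamiltonian graph of order $n$ with $\delta(G)\geq 3$. Then $s(G)\geq \rho n$.
\end{theorem}

An example of Jacobson and Lehel (see \cite{MPRRW}) shows that the order of magnitude cannot be improved. Take $t\geq 2$ copies of $K_{3,3}$, delete one edge from each, and join the copies into a ring by $t$ new edges between the vertices of degree $2$. The resulting graph is cubic and Hamiltonian, and it has $n=6t$ vertices. Its cycle lengths are $4$, $6$ and $4t,4t+2,\dots,6t$, so there are $n/6+3$ of them.

Theorem~\ref{thm:cycles} follows from a statement about paths. Let $Q$ be a path in a graph $G$. A \emph{chord} of $Q$ is an edge of $G$ that joins two vertices of $Q$ and does not belong to $Q$. We write $\mu(Q)$ for the number of vertices incident with a chord of $Q$, and $L(Q)$ for the set of lengths of those paths in $G[V(Q)]$ that have the same ends as $Q$.

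\begin{theorem}\label{thm:paths}
Every path $Q$ in every graph satisfies $|L(Q)|\geq\rho\,\mu(Q)$.
\end{theorem}

Here $\mu(Q)$ may be arbitrarily small compared with the length of $Q$. Hence the degree condition can be dropped, and an edge of the cycles can be prescribed.

\begin{corollary}\label{cor:edge}
Let $G$ be a graph in which $m$ vertices have degree at least $3$, and let $e$ be an edge of a Hamilton cycle of $G$. Then the cycles through $e$ have at least $\rho m$ different lengths.
\end{corollary}

Subdividing one of the ring edges in the example above shows that the order $m$ is best possible, however large $G$ is. We also get the following consequence for Hamilton-connected graphs, that is, graphs in which every two vertices are the ends of a Hamilton path.

\begin{corollary}\label{cor:hc}
In a Hamilton-connected graph of order $n\geq 4$, every two vertices are joined by paths of at least $\rho n$ different lengths.
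\end{corollary}

For regular graphs, the setting of the original conjecture, the cycles can be required to be almost spanning.

\begin{theorem}\label{thm:long}
Let $0<\varepsilon\leq 1$, and let $G$ be a regular Hamiltonian graph of order $n$ and degree at least $3$. Then at least $10^{-22}\varepsilon^2n$ integers in $[(1-\varepsilon)n,n]$ are lengths of cycles of $G$.
\end{theorem}

The proof shares the idea of independent local changes with the work of Balogh, Csaba, Jing and Pluh\'ar \cite{BCJP} on the discrepancy of Hamilton cycles. They place several local configurations, each with more than one setting, on a single cycle. The settings can then be changed independently, and their effects on the weight add up. When such configurations cannot be found, the graph is rigid enough to be analyzed directly. We use a similar dichotomy with length in the role of weight. In the rigid case many chords of $Q$ are pairwise non-crossing, and these give different lengths at once. In the other case we reroute $Q$ so that it contains two edge-disjoint subpaths $Q_1,Q_2$, each keeping a constant proportion of $\mu(Q)$. Then $L(Q)$ contains a translate of $L(Q_1)+L(Q_2)$.

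The rerouting loses a constant factor, so the inequality $|A+B|\geq|A|+|B|-1$ is too weak for an induction. To recover the loss we show that the set $4L(Q_2)-L(Q_2)$ has size $\Omega(\mu(Q_2))$. This is much easier than Theorem~\ref{thm:paths}, since the five paths involved need not be compatible with each other. By the Pl\"unnecke--Ruzsa inequality, adding $L(Q_2)$ then turns a lower bound of the form $\rho\mu$ into one of the form $\Omega(\rho^{4/5}\mu)$. For small $\rho$ this outweighs any fixed loss.

\subsection*{Remark} Rerouting along one chord or along two crossing chords is standard, see \cite{BGS, GKN, MPRRW}. Working with the chords between two disjoint subpaths, and adding up the changes of length made in separate places, are both central in \cite{BGS}. The main new ingredients here are Lemmas~\ref{lem:sums} and~\ref{lem:split}, and the induction that combines them.

\subsection*{Notation} Graphs are finite and simple. The length of a path is its number of edges, and a single vertex counts as a path. For sets $A,B$ of integers, $A\pm B=\{a\pm b\mid a\in A,\ b\in B\}$, and $kB$ is the sum of $k$ copies of $B$. If $Q=v_0v_1\dots v_N$ and $a<b$, we write $(a,b)$ for a chord $v_av_b$, and call $v_a$ its \emph{left end} and $v_b$ its \emph{right end}. Two chords \emph{cross} if they can be written as $(a,b)$ and $(c,d)$ with $a<c<b<d$. Reversing $Q$ interchanges left and right ends. So, after a possible reversal, $Q$ has at least $\mu(Q)/2$ chords with pairwise different right ends.

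\subsection*{Structure of the paper} Section~\ref{sec:sums} contains the additive part of the argument. In Section~\ref{sec:reroute} we carry out the rerouting, and prove Theorems~\ref{thm:cycles} and~\ref{thm:paths} together with the corollaries. Theorem~\ref{thm:long} is proved in Section~\ref{sec:long}.

\section{Sums and differences of path lengths}\label{sec:sums}

The only deep external result that we need is the Pl\"unnecke--Ruzsa inequality \cite{Pl, Ruzsa}. A short proof was given by Petridis \cite{Pet}.

\begin{lemma}\label{lem:PR}
Let $A,B$ be finite nonempty sets of integers with $|A+B|\leq K|A|$. Then $|kB-\ell B|\leq K^{k+\ell}|A|$ for all positive integers $k,\ell$.
\end{lemma}

The next lemma supplies the large set to which we apply it.

\begin{lemma}\label{lem:sums}
Every path $Q$ satisfies $|4L(Q)-L(Q)|\geq\mu(Q)/4$.
\end{lemma}

\begin{proof}
Let $Q=v_0\dots v_N$. We may assume that there is a set $\mathcal P$ of $m\geq\mu(Q)/2$ chords with different right ends. The \emph{saving} of a $v_0$--$v_N$ path in $G[V(Q)]$ is $N$ minus its length. Let $D$ be the set of all savings. Since $|4D-D|=|4L(Q)-L(Q)|$, it is enough to show that $|4D-D|\geq m/2$.

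Go through $\mathcal P$ in decreasing order of the right ends, and select a chord if it crosses none of the chords selected before. Let the selected chords be $(a_1,b_1),\dots,(a_r,b_r)$, indexed so that $b_1<\dots<b_r$.

Put $Q_0=Q$, and obtain $Q_t$ from $Q_{t-1}$ by replacing the subpath between $v_{a_t}$ and $v_{b_t}$ with the chord $(a_t,b_t)$. This is well defined. Indeed, by induction $Q_{t-1}$ visits its vertices in increasing order, and it misses exactly those $v_x$ for which $a_u<x<b_u$ for some $u<t$. Clearly $b_t$ is not such an index $x$, and neither is $a_t$, because the selected chords do not cross. The replaced subpath has length at least $2$, as $(a_t,b_t)$ is not an edge of $Q_{t-1}$. Therefore the savings $d_t$ of the paths $Q_t$ satisfy
\[
0=d_0<d_1<\dots<d_r,
\]
and the subpath replaced in step $t$ has length $d_t-d_{t-1}+1$. In particular, $|4D-D|\geq|D|>r$.

Now let $(x,y)\in\mathcal P$ be a chord that was not selected. It crosses a selected chord with a larger right end, so $x<a_u<y<b_u$ for some $u$. Let $t$ be the smallest index with $a_t<y<b_t$. We have $a_t\geq a_u$, since otherwise $a_t<a_u<b_t<b_u$ and two selected chords would cross. Writing $a=a_t$ and $b=b_t$, we get
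\[
x<a<y<b.
\]
By the minimality of $t$, the vertex $v_y$ lies on $Q_{t-1}$. Let $e$ be the distance from $v_a$ to $v_y$ along $Q_{t-1}$, and define
\[
\varphi(x,y):=d_{t-1}+e.
\]
Since $v_y$ is an inner vertex of the subpath replaced in step $t$, we have $d_{t-1}<\varphi(x,y)\leq d_t$. Hence the value of $\varphi$ determines $t$, then $e$, and then $y$. The right ends are different, so $\varphi$ is injective on the $m-r$ chords that were not selected.

We claim that $2\varphi(x,y)\in 4D-D$. Consider the following four paths.
\smallskip

(i) The path that follows $Q$ between $v_a$ and $v_y$, and follows $Q_{t-1}$ elsewhere. Its saving is $\sigma_0=d_{t-1}+e-(y-a)$.
\smallskip

(ii) The path $v_0\dots v_xv_y\dots v_N$. Its saving is $\sigma_1=y-x-1$.
\smallskip

(iii) The path $v_0\dots v_av_b\dots v_N$. Its saving is $\sigma_2=b-a-1$.
\smallskip

(iv) The path $v_0\dots v_xv_yv_{y-1}\dots v_av_b\dots v_N$, which uses both chords. Its saving is $\sigma_3=(a-x)+(b-y)-2$.
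\smallskip

We have $\sigma_1+\sigma_2-\sigma_3=2(y-a)$, and so
\[
2\varphi(x,y)=2\sigma_0+\sigma_1+\sigma_2-\sigma_3\in 4D-D,
\]
as claimed. Thus $|4D-D|\geq\max\{r,m-r\}\geq m/2$.
\end{proof}

A \emph{rerouting} of $Q$ is a path in $G[V(Q)]$ with the same ends as $Q$. Two subpaths of a rerouting can be altered independently, which gives our main inequality.

\begin{lemma}\label{lem:series}
Let $Q_1,Q_2$ be edge-disjoint subpaths, each of positive length, of a rerouting of $Q$. Then
\[
|L(Q)|^5\geq\frac14\,|L(Q_1)|^4\,\mu(Q_2).
\]
\end{lemma}

\begin{proof}
Put $A=L(Q_1)$ and $B=L(Q_2)$. The paths $Q_1,Q_2$ share at most one vertex, and such a vertex is an end of both. Hence replacing each of them by any of its own reroutings again gives a rerouting of $Q$. So $L(Q)$ contains a translate of $A+B$. Lemma~\ref{lem:PR} with $K=|A+B|/|A|$ gives $|A+B|^5\geq|A|^4|4B-B|$, and Lemma~\ref{lem:sums} finishes the proof.
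\end{proof}

\section{Rerouting of paths}\label{sec:reroute}

Our aim in this section is to find subpaths $Q_1,Q_2$ to which Lemma~\ref{lem:series} can be applied. We begin with two lemmas on the edges between a pair of paths.

Let $X=x_0\dots x_p$ and $Y=y_0\dots y_q$ be vertex-disjoint paths in $G$. A \emph{set of rungs} is a set $P$ of edges between $X$ and $Y$ whose ends in $Y$ are pairwise different. The ends in $X$ are allowed to coincide. We write $\langle i,j\rangle$ for the rung $x_iy_j$. The rungs $\langle i,j\rangle$ and $\langle i',j'\rangle$ \emph{cross} if $(i-i')(j-j')<0$, and a \emph{ladder} is a set of pairwise non-crossing rungs. Observe that the rungs $\langle i,j\rangle$ of a ladder have pairwise different sums $i+j$.

\begin{lemma}\label{lem:zigzag}
Let $P$ be a nonempty set of rungs. There are a ladder $\Lambda\subseteq P$ and a $y_0$--$x_p$ path $R$ in $X\cup Y\cup P$ such that at least $(|P|-|\Lambda|)/4$ rungs are chords of $R$.
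\end{lemma}

\begin{proof}
We choose the rungs $\langle i_1,j_1\rangle,\dots,\langle i_r,j_r\rangle$ of $\Lambda$ one after the other. Put $j_0=-1$. If there are rungs $\langle i,j\rangle$ with $j>j_a$, let $\langle i_{a+1},j_{a+1}\rangle$ be the one among them with $i$ smallest and, subject to this, $j$ largest. If there are none, stop. By this rule both $i_a$ and $j_a$ increase strictly, and $j_r$ is the largest second coordinate in $P$.

Let $S_0=Y$ and $S_r=X$, and choose $S_1,\dots,S_{r-1}\in\{X,Y\}$ independently and uniformly at random. The path $R$ has stages $0,\dots,r$. In stage $0$ it runs along $Y$ from $y_0$ to $y_{j_1}$, and in stage $r$ it runs along $X$ from $x_{i_r}$ to $x_p$. In stage $a$, where $0<a<r$, it runs along $S_a$ from the $a$-th rung of $\Lambda$ to the next one. Between stages $a-1$ and $a$ it traverses the rung $\langle i_a,j_a\rangle$ if $S_{a-1}\neq S_a$. As both coordinates increase strictly, $R$ is indeed a path.

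Let $\langle i,j\rangle\in P\setminus\Lambda$. There is $b$ with $0\leq b<r$ and $j_b<j<j_{b+1}$, and the choice of $\Lambda$ gives $i\geq i_{b+1}$. Let $a$ be the largest index with $i_a\leq i$, so that $0\leq b<a\leq r$. If $S_b=Y$ and $S_a=X$, then both $y_j$ and $x_i$ lie on $R$, and $\langle i,j\rangle$ is a chord of $R$. This happens with probability at least $1/4$. The lemma follows by linearity of expectation.
\end{proof}

A \emph{linkage} of $X,Y$ is a pair of vertex-disjoint paths in $X\cup Y\cup P$, each leading from $\{x_0,y_0\}$ to $\{x_p,y_q\}$. The pair $X,Y$ is itself a linkage, but no rung is a chord of either of its paths. We show that a different linkage does much better, unless there is a large ladder.\begin{lemma}\label{lem:link}
Let $P$ be a set of rungs. There are a ladder $\Lambda\subseteq P$ and a linkage $R_1,R_2$ such that
\begin{equation}\label{eq:link}
|\Lambda|+4c\geq|P|/6,
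\end{equation}
where $c$ is the number of rungs that are chords of $R_1$ or of $R_2$. In particular, if $|P|\geq54k$, then either $P$ contains a ladder of $k$ rungs, or some linkage contains a path $R$ with $\mu(R)\geq k$.
\end{lemma}

\begin{proof}
We use induction on $|P|$. If no two rungs cross, take $\Lambda=P$ and the linkage $X,Y$. Otherwise, let $f=\langle i_0,j_0\rangle$ be a rung that crosses the largest number of rungs, say $\Delta\geq1$. The statement is unchanged when both $X$ and $Y$ are reversed. So we may assume that
\[
P^0:=\{\langle i,j\rangle\in P\mid i>i_0,\ j<j_0\}
\]
has at least $\Delta/2$ elements. Let $i_1$ be the largest first coordinate in $P^0$, attained by a rung $g$. Let $j_1$ be the smallest second coordinate in $P^0$, attained by a rung $h$. Put
\[
P^-:=\{\langle i,j\rangle\in P\mid i\leq i_0,\ j<j_1\},\qquad
P^+:=\{\langle i,j\rangle\in P\mid i\geq i_1,\ j>j_0\}.
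\]

Every rung $\langle i,j\rangle$ outside $P^-\cup P^+$ crosses one of $f,g,h$. The rung $f$ itself crosses $g$. If $j>j_0$, then $i<i_1$, and the rung crosses $g$. If $j<j_0$ and $i>i_0$, it crosses $f$. Finally, suppose that $j<j_0$ and $i\leq i_0$. Then $j\geq j_1$, and $j\neq j_1$ because the rung is not $h$, so it crosses $h$. By the choice of $f$ we obtain
\begin{equation}\label{eq:loss}
|P|-|P^-|-|P^+|\leq3\Delta\leq6|P^0|.
\end{equation}

Apply the induction hypothesis to $P^-$ with the paths $x_0\dots x_{i_0}$ and $y_0\dots y_{j_1}$. Apply it also to $P^+$ with the paths $x_{i_1}\dots x_p$ and $y_{j_0}\dots y_q$. In between, apply Lemma~\ref{lem:zigzag} to $P^0$ with the paths $x_{i_0+1}\dots x_{i_1}$ and $y_{j_1}\dots y_{j_0-1}$. This gives a $y_{j_1}$--$x_{i_1}$ path that is disjoint from $f=x_{i_0}y_{j_0}$. Together with $f$ it forms a linkage from $\{x_{i_0},y_{j_1}\}$ to $\{x_{i_1},y_{j_0}\}$.

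Consecutive ones among these three linkages meet only in their common ends, and the first and last are disjoint. So they concatenate to a linkage $R_1,R_2$ of $X,Y$. A chord of one of the pieces is a chord of $R_1$ or of $R_2$. No two rungs from different sets among $P^-,P^0,P^+$ cross, so the union $\Lambda$ of the three ladders is a ladder. Adding the three estimates and using \eqref{eq:loss}, we get
\[
|\Lambda|+4c\geq\frac{|P^-|}{6}+|P^0|+\frac{|P^+|}{6}\geq\frac{|P|}{6}.
\]

For the last assertion, suppose that $|P|\geq54k$ and $|\Lambda|<k$. Then \eqref{eq:link} gives $c>2k$, so one of $R_1,R_2$ has at least $k$ rungs as chords. These have different ends in $Y$.
\end{proof}

We can now state the dichotomy described in the introduction.

\begin{lemma}\label{lem:split}
Let $k$ be a positive integer, and let $Q$ be a path with $\mu(Q)\geq900k$. Then either $|L(Q)|\geq k$, or some rerouting of $Q$ has edge-disjoint subpaths $Q_1,Q_2$ with $\mu(Q_1),\mu(Q_2)\geq k$.
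\end{lemma}

\begin{proof}
Let $Q=v_0\dots v_N$. We may assume that there is a set $\mathcal P$ of $450k$ chords with different right ends. Let $v_z$ be the $k$-th of these right ends along $Q$, so that $\mu(v_0\dots v_z)\geq k$. If at least $k$ chords $(a,b)\in\mathcal P$ have $a\geq z$, then also $\mu(v_z\dots v_N)\geq k$, and we are done. Otherwise more than $448k$ chords $(a,b)\in\mathcal P$ satisfy $a<z<b$. Keep $432k$ of them.

Put $x_i=v_i$ for $0\leq i<z$ and $y_j=v_{N-j}$ for $0\leq j<N-z$. The chords that we kept form a set of rungs between the paths $x_0x_1\dots$ and $y_0y_1\dots$. List them in decreasing order of $j$, and cut the list into four consecutive groups $B_1,\dots,B_4$ of $108k$ rungs each. In $B_t$ choose a median rung $\langle i_t,j_t\rangle$ with respect to the first coordinate. That is, at least $54k$ rungs of $B_t$ have $i\leq i_t$, and at least $54k$ have $i\geq i_t$. We distinguish two cases.
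\medskip

\Case{1}{We have $i_1<i_2<i_3<i_4$.}

Let $Q_1$ run along $Q$ from $v_0$ to $x_{i_2}$, traverse $\langle i_2,j_2\rangle$, and then run backwards along $Q$ from $y_{j_2}$ to $v_z$. Let $Q_2$ continue backwards from $v_z$ to $x_{i_3}$, traverse $\langle i_3,j_3\rangle$, and then run forwards from $y_{j_3}$ to $v_N$. Since
\[
i_2<i_3<z<N-j_2<N-j_3,
\]
the union of $Q_1$ and $Q_2$ is a rerouting of $Q$. Every rung of $B_1$ with $i\leq i_1$ is a chord of $Q_1$, and every rung of $B_4$ with $i\geq i_4$ is a chord of $Q_2$. Hence $\mu(Q_1),\mu(Q_2)\geq54k$.
\medskip

\Case{2}{We have $i_t\geq i_{t+1}$ for some $t\in\{1,2,3\}$.}

Let $p=i_t$, and let $q$ be the largest second coordinate in $B_{t+1}$. Let $Q_1$ be the subpath of $Q$ from $x_p$ to $y_q$. Every rung of $B_t$ with $i\geq p$ is a chord of $Q_1$, so $\mu(Q_1)\geq54k$.

At least $54k$ rungs of $B_{t+1}$ have $i\leq i_{t+1}\leq p$. They form a set of rungs between $X=x_0\dots x_p$ and $Y=y_0\dots y_q$, and we apply Lemma~\ref{lem:link} to them.

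Suppose first that we get a ladder of $k$ rungs. Each rung $\langle i,j\rangle$ gives the rerouting $x_0\dots x_iy_j\dots y_0$ of $Q$, whose length is $i+j+1$. These lengths are different, so $|L(Q)|\geq k$.

Otherwise we get a linkage $R_1,R_2$ with, say, $\mu(R_1)\geq k$. The paths $X$ and $Y$ meet $Q_1$ only in $x_p$ and $y_q$. Therefore $R_1\cup Q_1\cup R_2$ is a rerouting of $Q$, and we take $Q_2=R_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:paths}]
We use induction on the number of vertices of $Q$. Write $\mu=\mu(Q)$. If $\mu<900$, then $|L(Q)|\geq1\geq\rho\mu$. Otherwise apply Lemma~\ref{lem:split} with $k=\lfloor\mu/900\rfloor\geq\mu/1800$. If $|L(Q)|\geq k$, we are done.

In the remaining case we have subpaths $Q_1,Q_2$ as in the lemma. Both have positive length, so $Q_1$ has fewer vertices than $Q$. By induction $|L(Q_1)|\geq\rho k$, and Lemma~\ref{lem:series} gives
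\[
|L(Q)|^5\geq\frac{\rho^4k^5}{4}\geq\frac{\rho^4\mu^5}{4\cdot1800^5}\geq\rho^5\mu^5,
\]
since $4\cdot1800^5<10^{17}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycles} and Corollaries~\ref{cor:edge} and~\ref{cor:hc}]
Let $C$ be a Hamilton cycle through $e$, and consider the path $Q=C-e$ in the graph $G-e$. Every vertex that has degree at least $3$ in $G$ is incident with an edge outside $C$, and this edge is a chord of $Q$. Each rerouting of $Q$ in $G-e$ forms a cycle with $e$. So Theorem~\ref{thm:paths} implies Corollary~\ref{cor:edge}, and the case $m=n$ gives Theorem~\ref{thm:cycles}.

A Hamilton-connected graph of order $n\geq4$ has minimum degree at least $3$. Indeed, it is Hamiltonian, and the two neighbors of a vertex of degree $2$ could not be the ends of a Hamilton path. Hence every Hamilton path $Q$ has $\mu(Q)=n$, and Corollary~\ref{cor:hc} follows.
\end{proof}

\section{Long cycles in regular graphs}\label{sec:long}

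\begin{proof}[Proof of Theorem~\ref{thm:long}]
Let $C$ be a Hamilton cycle of $G$. We may assume that $\varepsilon^2n\geq20000$, since otherwise the single length $n$ is enough. Put $t=\lceil8/\varepsilon\rceil\leq9/\varepsilon$, and split the vertices of $C$ into $t$ arcs of almost equal size, which we call \emph{blocks}. Each block has between $n/(2t)$ and $2n/t$ vertices, so four blocks contain at most $\varepsilon n$ vertices. Let
\[
k:=\left\lfloor\frac{\varepsilon^2n}{162\cdot54}\right\rfloor\geq\max\left\{2,\ \frac{\varepsilon^2n}{20000}\right\}.
\]
It suffices to find cycles of at least $\rho k$ different lengths, each of which covers all vertices outside at most four blocks.

The graph $G-E(C)$ is regular of positive degree. Hall's theorem, applied to its bipartite double cover, gives a permutation $\pi$ of $V(G)$ such that $v\pi(v)\in E(G)\setminus E(C)$ for every $v$. For each block $I$ choose a block $J$, its \emph{partner}, such that $\pi$ maps at least
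\[
\frac{n}{2t^2}\geq\frac{\varepsilon^2n}{162}\geq54k
\]
vertices of $I$ into $J$. We measure distances between blocks in their cyclic order.
\medskip

\Case{1}{Some block $I$ is at distance at most $1$ from its partner $J$.}

Let $Q$ be the arc of $C$ formed by $I\cup J$. Then $\mu(Q)\geq k$. Replacing $Q$ in $C$ by its reroutings, we obtain the required cycles from Theorem~\ref{thm:paths}.
\medskip

\Case{2}{Every block is at distance at least $2$ from its partner.}

Choose $I$ so that the distance to its partner $J$ is as small as possible. Let $I'$ be an inner block of a shortest sequence of consecutive blocks from $I$ to $J$. By the choice of $I$, the partner $J'$ of $I'$ is not in this sequence. Thus $I,I',J,J'$ are four different blocks, and they appear on $C$ in this cyclic order.

Deleting $I$ and $J$ from $C$ leaves two arcs, an arc $A$ containing $I'$ and an arc $B$ containing $J'$. Regard $I$ and $J$ as paths $X$ and $Y$, both directed from $B$ towards $A$. The edges $v\pi(v)$ with $v\in I$ and $\pi(v)\in J$ form a set of at least $54k$ pairwise disjoint rungs. Apply Lemma~\ref{lem:link} to them.

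Suppose first that we get a linkage containing a path $R$ with $\mu(R)\geq k$. Replacing $X$ and $Y$ in $C$ by this linkage gives a single cycle that contains $A$ and $B$. Replacing $R$ in it by its reroutings, we obtain the required cycles from Theorem~\ref{thm:paths}.

Otherwise we get a ladder $\langle i_1,j_1\rangle,\dots,\langle i_k,j_k\rangle$, indexed so that both coordinates increase strictly. Let $C_A$ be the cycle formed by $\langle i_k,j_k\rangle$ and the arc of $C$ between its ends that contains $A$. For $u<k$, let $C_u$ be the cycle formed by $\langle i_u,j_u\rangle$ and the arc of $C$ between its ends that contains $B$. Each $C_u$ is disjoint from $C_A$, and the cycles $C_1,\dots,C_{k-1}$ have different lengths.

Fix two disjoint edges between $I'$ and $J'$. In each of $I'$ and $J'$, delete the edges and inner vertices of the subpath between the ends of these two edges, and then add the two edges. This merges $C_A$ and $C_u$ into one cycle, and it changes the total length by an amount that does not depend on $u$. We obtain cycles of $k-1\geq\rho k$ different lengths, each covering all vertices outside $I\cup I'\cup J\cup J'$.
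\end{proof}

\noindent{\bf Remark.} We did not try to optimize $\rho$, and our argument does not determine the best constant in Theorem~\ref{thm:cycles}. It is natural to ask whether the example of Jacobson and Lehel is asymptotically extremal, that is, whether $s(G)\geq(1/6-o(1))n$ for all cubic Hamiltonian graphs. We also leave open whether Theorem~\ref{thm:long} holds under the condition $\delta(G)\geq3$ alone. In that setting Gir\~ao, Kittipassorn and Narayanan \cite{GKN} showed that there is a second cycle of length $(1-o(1))n$.

\begin{thebibliography}{99}

\bibitem{BCJP} J.~Balogh, B.~Csaba, Y.~Jing and A.~Pluh\'ar, On the discrepancies of graphs, \emph{Electron. J. Combin.} {\bf 27} (2020), Paper 2.12.

\bibitem{Bondy} J.~A.~Bondy, Pancyclic graphs I, \emph{J. Combin. Theory Ser. B} {\bf 11} (1971), 80--84.

\bibitem{BGS} M.~Buci\'c, L.~Gishboliner and B.~Sudakov, Cycles of many lengths in Hamiltonian graphs, \emph{Forum Math. Sigma} {\bf 10} (2022), e70.

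\bibitem{FK} L.~Friedman and M.~Krivelevich, Cycle lengths in expanding graphs, \emph{Combinatorica} {\bf 41} (2021), 53--74.

\bibitem{GKN} A.~Gir\~ao, T.~Kittipassorn and B.~Narayanan, Long cycles in Hamiltonian graphs, \emph{Israel J. Math.} {\bf 229} (2019), 269--285.

\bibitem{MPRRW} K.~G.~Milans, F.~Pfender, D.~Rautenbach, F.~Regen and D.~B.~West, Cycle spectra of Hamiltonian graphs, \emph{J. Combin. Theory Ser. B} {\bf 102} (2012), 869--874.

\bibitem{Pet} G.~Petridis, New proofs of Pl\"unnecke-type estimates for product sets in groups, \emph{Combinatorica} {\bf 32} (2012), 721--733.

\bibitem{Pl} H.~Pl\"unnecke, Eine zahlentheoretische Anwendung der Graphentheorie, \emph{J. Reine Angew. Math.} {\bf 243} (1970), 171--183.

\bibitem{Ruzsa} I.~Z.~Ruzsa, An application of graph theory to additive number theory, \emph{Scientia Ser. A} {\bf 3} (1989), 97--109.

\bibitem{V} J.~Verstra\"ete, Extremal problems for cycles in graphs, in \emph{Recent Trends in Combinatorics}, IMA Vol. Math. Appl. {\bf 159}, Springer, 2016, 83--116.

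\end{thebibliography}

\end{document}
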